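\documentclass[12pt,leqno]{article}

\usepackage{mathtools,amsthm,amssymb,enumitem,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\GG}{\Ga\backslash G}
\newcommand{\one}{\mathbf{1}}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
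\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{conjecture*}{Singularity conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\title{Absolutely continuous harmonic measures for\\ finitely supported random walks on lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Kaimanovich and Le Prince conjectured that the harmonic measure of a finitely supported random walk is singular with respect to the Lebesgue measure of the flag manifold. Counterexamples were found in non-discrete groups, which left the conjecture for discrete groups. We disprove it for discrete groups. Every irreducible lattice of real rank at least four, for example $\SL(n,\Z)$ with $n\ge5$, carries a symmetric, finitely supported, generating probability measure whose harmonic measure on the full flag manifold has a square-integrable density. On partial flag manifolds rank two suffices. The mechanism is the \emph{transience} of the separation of the rays that code a given flag.
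\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Fur} Furstenberg showed that a lattice $\Ga$ in a semisimple Lie group $G$ carries a random walk whose harmonic measure is the Lebesgue measure of the full flag manifold $\F=G/P$. Here the \emph{harmonic measure} of a probability measure $\mu$ on $\Ga$ is the probability measure $\nu$ on $\F$ with $\mu*\nu=\nu$. It is unique when the support of $\mu$ generates a Zariski dense subgroup \cite[Chapter 10]{BQ16}. Furstenberg's measures have infinite support, and this was expected to be unavoidable.

\begin{conjecture*}[\cite{KL}, for discrete groups]
If $\mu$ is finitely supported and its support generates a discrete Zariski dense subgroup of $\SL(n,\R)$, then its harmonic measure on the full flag manifold is singular with respect to the Lebesgue measure.
\end{conjecture*}

Kaimanovich and Le Prince did not assume discreteness. Without that assumption the statement was disproved by B\'ar\'any, Pollicott and Simon \cite{BPS} and by Bourgain \cite{Bou}. For discrete groups, all earlier results on the conjecture known to us establish singularity; see Section~\ref{sec:history}. We show that the conjecture fails for discrete groups as well.

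Throughout, $G$ is a connected semisimple Lie group with finite center, without compact factors, and of real rank $r\ge2$. The lattice $\Ga<G$ is irreducible, and it need not be uniform.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:A}
If $r\ge4$, then there is a symmetric, finitely supported probability measure on $\Ga$ whose support generates $\Ga$ and whose harmonic measure on $G/P$ is equivalent to the Lebesgue measure, with density in $L^2$.
\end{theorem}

\noindent The measures are explicit. They are obtained by restricting to $\Ga$ a bi-$K$-invariant function that is spread over a large region of the Weyl chamber (Definition~\ref{def:mu}). An intermediate step of the proof works in every higher rank.

\begin{theorem}[Corollary~\ref{cor:partial}]\label{thm:B}
If $r\ge2$, then there is a symmetric, finitely supported probability measure on $\Ga$ whose support generates $\Ga$ and whose harmonic measure on $G/P'$ has a density in $L^2$ for every non-minimal parabolic subgroup $P'$.
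\end{theorem}

A related picture appears in the work of Kapovich, Kim and Lee \cite{KKL} on structural stability. Following Sullivan \cite{Sul}, they use finitely many expanding elements of a uniform lattice to code each flag by rays in the group. In rank one, two rays that code the same point fellow-travel. Their observation is that in higher rank such rays are only confined to a common Weyl cone, inside which they meander, and that an argument based on expansion can survive the loss of fellow-traveling.

For random walks this loss is an advantage. Apply $n$ steps of the walk to the Lebesgue measure. The resulting density at a flag $\xi$ is a sum over words of length $n$, each weighted by its probability and by the factor by which its inverse expands volume at $\xi$. It is thus a weighted count of the rays coding $\xi$, and its squared $L^2$-norm counts pairs of rays coding the same flag. The separation of two such rays behaves like a random walk in the $r-1$ directions of the Weyl cone transverse to the drift. When $r-1\ge3$ this walk is transient. The two rays then meet rarely, and the $L^2$-norm stays bounded. This is also how the second moment method works for directed polymers \cite{IS,Bol}.

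The preceding paragraph is only motivation. Two distant rays are not independent, since each of them determines $\xi$. Our substitute for independence is an exact identity on $\GG$ (Lemma~\ref{lem:transfer}), combined with a spectral gap along each simple root (Proposition~\ref{prop:gap}). Transience then appears as the convergence of an integral (Lemma~\ref{lem:transience}), which is the only place where $r\ge4$ is used. We do not use the stability theorem of \cite{KKL}, which is one reason why cusps cause no difficulty. We make no assertion about rank one, or about the full flag manifold in ranks two and three.

\section{Notation and preliminaries}

We write $X\lesssim Y$ if $X\le CY$ for a constant $C$. Constants may depend on $G$, on $\Ga$, on auxiliary functions fixed once and for all, and on the order of a norm or of a derivative. They never depend on the large parameter $t$ introduced in Section~\ref{sec:walk}. The symbol $\ep_t$ denotes a positive quantity that tends to $0$ as $t\to\infty$; it may change from line to line.

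\subsection{Flag manifolds}

We refer to \cite{BQ16} and \cite{Hel} for the following facts. Let $G=KAN$ be an Iwasawa decomposition, $P=MAN$ the minimal parabolic subgroup, and $\bar N$ the group opposite to $N$. Let $\fa$ be the Lie algebra of $A$ and $2\rho$ the sum of the positive roots with multiplicities. The Cartan projection $\ka:G\to\fa^+$ satisfies $|\ka(hgh')-\ka(g)|\le|\ka(h)|+|\ka(h')|$.

Let $d\eta$ be the $K$-invariant probability measure on $\F=G/P$. Let $\eta_0$ be the flag fixed by $P$ and $\xi_0$ the flag fixed by $MA\bar N$. The \emph{Iwasawa cocycle} $\si:G\times\F\to\fa$ is defined by $gk\in K\exp(\si(g,k\eta_0))N$. It satisfies $\si(gh,\eta)=\si(g,h\eta)+\si(h,\eta)$ and $|\si(g,\eta)|\le|\ka(g)|$. It measures the expansion of volume:
\begin{equation}\label{eqn:jac}
\int_\F\phi(g\eta)\,e^{-2\rho\si(g,\eta)}\,d\eta=\int_\F\phi\,d\eta .
\end{equation}

For a simple root $\al$, let $U_\al=\exp(\fg_{-\al}+\fg_{-2\al})$, and let $P_\al$ be the parabolic subgroup generated by $P$ and $U_\al$. Then $P_\al\cap\bar N=U_\al$. The fibers of $\F\to G/P_\al$ will be called \emph{$\al$-fibers}. If $\eta$ and $\eta'$ lie in the same $\al$-fiber, then $\si(g,\eta)-\si(g,\eta')$ is a multiple of the coroot of $\al$.

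Let $V\subset\bigwedge^{\dim N}\fg$ be the irreducible representation generated by the top exterior power of the Lie algebra of $N$. Its highest weight is $2\rho$, with multiplicity one. Give $V$ a $K$-invariant inner product for which $A$ is symmetric. Each flag $\eta$ determines a unit vector $x_\eta\in V$ up to sign, and
\[
|gx_\eta|=e^{2\rho\si(g,\eta)},\qquad \|g\|=e^{2\rho\ka(g)}.
\]
We put $D(g,\eta)=\|g\|/|gx_\eta|\ge1$. The metric $d(\eta,\eta')=|x_\eta\wedge x_{\eta'}|$ is bi-Lipschitz to a Riemannian one. With $D=D(g,\eta)$ and $D'=D(g,\eta')$, linear algebra gives
\begin{equation}\label{eqn:contract}
\begin{aligned}
d(g\eta,g\eta')&\le e^{-\min_\al\al(\ka(g))}\,DD'\,d(\eta,\eta'),\\
|2\rho\si(g,\eta)-2\rho\si(g,\eta')|&\le\log\big(1+2DD'\,d(\eta,\eta')\big).
\end{aligned}
\end{equation}

\subsection{Pairs of flags}

Write $g\in G$ as $g=k\bar ne^{H(g)}$ with $k\in K$, $\bar n\in\bar N$ and $H(g)\in\fa$. Define
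\[
\De(g)=e^{-2\rho\si(g,\xi_0)-2\rho\si(g,\eta_0)}=e^{-2\rho\si(\bar n,\eta_0)}
=|\langle x_{\bar n\eta_0},x_{\eta_0}\rangle|\le1 .
\]
This number depends only on the pair of flags $(g\xi_0,g\eta_0)$, and it measures their transversality. We have $\si(g,\eta_0)=H(g)+\si(\bar n,\eta_0)$, and $H(g)$ is the image of $\si(g,\xi_0)$ under the longest element of the Weyl group. By the cocycle identity, the functions $\log\De(g)$, $H(g)$ and $\si(g,\eta_0)$ have bounded derivatives with respect to left translation.

The Haar measure is proportional to $dk\,d\bar n\,dH$, and $d\eta$ is proportional to $\De(\bar n)\,d\bar n$ in the chart $\bar n\mapsto\bar n\eta_0$. Therefore the map $g\mapsto(g\xi_0,g\eta_0,\si(g,\eta_0))$ identifies $G/M$ with a conull open subset of $\F\times\F\times\fa$, and
\begin{equation}\label{eqn:haar}
\De(g)\,dg\ \text{ corresponds to a constant multiple of }\ d\xi\,d\eta\,dH .
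\end{equation}
The same holds if the last coordinate is replaced by $H(g)$.

\begin{lemma}\label{lem:tails}
There are $\de_0\in(0,1)$ and $b>0$ such that, for all $g\in G$ and $\bar n\in\bar N$,
\[
\int_\F|\langle x_\eta,x_{\eta_0}\rangle|^{-\de_0}d\eta<\infty,\qquad
\int_\F D(g,\eta)^{\de_0}d\eta\lesssim1,\qquad
\|\Ad\,\bar n\|\lesssim\De(\bar n)^{-b}.
\]
\end{lemma}

\begin{proof}
A small negative power of a non-zero real-analytic function on a compact connected manifold is integrable. This gives the first statement. The second follows, because $D(e^H,\eta)\le|\langle x_\eta,x_{\eta_0}\rangle|^{-1}$ for $H\in\fa^+$. The function $\langle x_\eta,x_{\eta_0}\rangle$ vanishes off the cell $\bar N\eta_0$, so $\De^{-2}$ is a proper polynomial on $\bar N$. By the {\L}ojasiewicz inequality it grows at least like a positive power of the norm.
\end{proof}

\subsection{Lattices}

Normalize the Haar measure so that $\GG$ has volume one. Let $R$ be the right regular representation on $L^2(\GG)$, and write $\Psi^\circ=\Psi-\int\Psi$. Choose a compact symmetric neighborhood $O$ of the identity whose translates $O\ga$, $\ga\in\Ga$, are disjoint. For every function $\Phi\ge0$ on $G$ we then have the \emph{packing inequality}
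\begin{equation}\label{eqn:packing}
\sum_{\ga\in\Ga}\Phi(\ga g)\lesssim\int_G\sup_{h\in O}\Phi(hg')\,dg' .
\end{equation}
It is uniform in $g\in G$, even when $\Ga$ is not cocompact.

We shall use the exponential decay of matrix coefficients in the following form.

\begin{theorem}\label{thm:mixing}
Let $S$ be either $G$ or a connected subgroup of $G$ locally isomorphic to $\SL(2,\R)$. There is $c>0$ such that, for $g\in S$,
\[
|\langle R(g)\Psi_1^\circ,\Psi_2^\circ\rangle|\lesssim e^{-c|\ka(g)|}\,\|\Psi_1\|_S\,\|\Psi_2\|_S .
\]
Here $\|\Psi\|_S$ is the sum of the $L^2$-norms of $\Psi$ and of its first derivatives along a basis of the Lie algebra of $S$.
\end{theorem}

\noindent Indeed, the action of $G$ on $\GG$ has a strong spectral gap \cite{KS}, and so does the action of $S$ \cite{Nev}. The resulting estimate, with Sobolev norms of higher order on $S$, is recalled in \cite[Section 1.1]{BEG}. Mollifying along $S$ reduces the order to one, at the cost of decreasing $c$.

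\section{The random walks and their transfer operators}\label{sec:walk}

\subsection{The measures \texorpdfstring{$\mu_t$}{mu}}

Fix a smooth probability density $p$ on $\fa$ that is compactly supported in the open Weyl chamber and invariant under the opposition involution. Let $m_t$ be the law of $ke^{tY}k'$, where $Y$ has density $p$, the elements $k,k'$ are uniform in $K$, and the three are independent. Fix also a smooth, compactly supported, bi-$K$-invariant probability density $\chi$ on $G$.

\begin{definition}\label{def:mu}
For $t\ge1$ put
\[
q_t(g)=\iint\chi(gg'h)\,\chi(g')\,dg'\,dm_t(h),\qquad
c_t=\sum_{\ga\in\Ga}q_t(\ga),\qquad \mu_t(\ga)=q_t(\ga)/c_t .
\]
\end{definition}

\begin{lemma}\label{lem:mu}
We have $c_t\to1$. For large $t$, the measure $\mu=\mu_t$ is symmetric and finitely supported, and its support generates $\Ga$. The Cartan projections of its support lie within bounded distance of $t\,\supp p$. Moreover, uniformly in $\ga$ and $\eta$,
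\begin{equation}\label{eqn:mu}
\mu(\ga)\lesssim t^{-r}e^{-2\rho\ka(\ga)},\qquad
\sum_\ga\mu(\ga)e^{-2\rho\si(\ga,\eta)}\lesssim1,\qquad
\sum_\ga\mu(\ga)D(\ga,\eta)^{\de_0}\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
The measure $m_t$ is symmetric, and hence so is $q_t$. With $\Psi(g)=\sum_\ga\chi(\ga g)$ we have $c_t=\int\langle R(h)\Psi,\Psi\rangle\,dm_t(h)$, which tends to $1$ by Theorem~\ref{thm:mixing}.

Choose $Y_0$ with $p(Y_0)>0$. Since $\langle R(e^{tY_0})\Psi,\Psi\rangle>0$ for large $t$, some $\ga\in\Ga$ has $\ka(\ga)=tY_0+O(1)$. For large $t$ the support of $\mu$ then contains $\ga^{-1}$ and $\ga\ga'$ for every $\ga'$ in a fixed finite generating set. So it generates $\Ga$.

By the integration formula for $G=KA^+K$, the density of $m_t$ is $\lesssim t^{-r}e^{-2\rho\ka}$. Therefore $q_t\lesssim t^{-r}e^{-2\rho\ka}$, and $q_t$ vanishes unless $\ka$ is within bounded distance of $t\,\supp p$. This gives a bi-$K$-invariant majorant of $q_t$ with bounded integral. The last two estimates follow by applying \eqref{eqn:packing}, averaging over right translation by $K$, and using \eqref{eqn:jac} and Lemma~\ref{lem:tails}.
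\end{proof}

\subsection{One step equidistributes}

For $\te\in\fa^*$ with $|\te|\le1$, define operators on $L^2(\F)$ by
\[
L_\te v(\eta)=\sum_\ga\mu(\ga)e^{-(2\rho+i\te/t)\si(\ga,\eta)}v(\ga\eta),\qquad
T_\te\phi(\eta)=\sum_\ga\mu(\ga)e^{i\te\si(\ga,\eta)/t}\phi(\ga\eta).
\]
By \eqref{eqn:jac} and the symmetry of $\mu$, we have $\int\phi\,L_\te v=\int v\,T_\te\phi$, and $L:=L_0$ is convolution by $\mu$ acting on densities. By \eqref{eqn:mu},
\begin{equation}\label{eqn:T0}
\|T_0\phi\|_2^2\le\int T_0|\phi|^2=\int|\phi|^2\,L1\lesssim\|\phi\|_2^2 .
\end{equation}
Thus $\|L_\te\|\le C_0$ for a constant $C_0\ge1$. Since $|\si|\lesssim t$ on the support of $\mu$, each $\te$-derivative of $L_\te$ also has bounded norm.

Let $Q\phi=\phi-\int\phi$, let $E_\al$ be the operator of averaging over the $\al$-fibers, and let $\hat p(\te)=\int e^{i\te(Y)}p(Y)\,dY$.

\begin{proposition}\label{prop:onestep}
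For $|\te|\le1$ and every simple root $\al$,
\[
\textup{(a)}\ \ \|L_\te1-\hat p(\te)\|_2\le\ep_t,\qquad\qquad
\textup{(b)}\ \ \|E_\al T_\te QE_\al\|_{L^2\to L^2}\le\ep_t .
\]
\end{proposition}

\begin{proof}
For a complex linear form $\la$ on $\fa$, put
\[
J_\la v(g)=\sum_\ga\chi(\ga g)\,e^{-\la\si(\ga g,\eta_0)}\,v(\ga g\eta_0).
\]
For bounded $\la$, the map $J_\la:L^2(\F)\to L^2(\GG)$ is bounded, by \eqref{eqn:packing} and the Cauchy--Schwarz inequality. Let $\tilde m_t$ be the law of $y\in AN$ in the decomposition $h=ky$, where $h$ has law $m_t$. With $\la=2\rho+i\te/t$ and $\la'=-i\te/t$, we claim that
\begin{equation}\label{eqn:factor}
c_t\int_\F\phi\,L_\te v=\int e^{i\te\si(y,\eta_0)/t}\Big(\int_{\GG}R(y)J_\la v\cdot J_{\la'}\phi\Big)\,d\tilde m_t(y).
\end{equation}
Put $\Theta_\ga(\eta)=\phi(\eta)e^{-\la\si(\ga,\eta)}v(\ga\eta)$. After unfolding $J_{\la'}\phi$ and using the cocycle identity, the right side becomes
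\[
\sum_\ga\int_G\chi(g)\,e^{-2\rho\si(g,\eta_0)}\,\Theta_\ga(g\eta_0)
\Big[\int\chi(\ga gy)\,e^{-2\rho\si(y,\eta_0)}\,d\tilde m_t(y)\Big]dg .
\]
The factor $e^{-2\rho\si(y,\eta_0)}$ converts the right Haar measure of $AN$ into the left one. Since $m_t$ has a bi-$K$-invariant density, the bracket equals $\int\chi(\ga gh)\,dm_t(h)$, which is right $K$-invariant in $g$. Averaging over $g\mapsto gk$ and using \eqref{eqn:jac}, we obtain $\sum_\ga q_t(\ga)\int\Theta_\ga$. This proves \eqref{eqn:factor}.

Next, for $h=ke^{tY}k'$ write $y=e^{tY}y'$. The laws of $y'$ are tight as $t\to\infty$. Indeed, almost every $k'$ has the form $\bar n\,m\,y_0$ with $m\in M$ and $y_0\in AN$. Since $e^{tY}\bar ne^{-tY}\to e$, we have $y=y_1e^{tY}y_0$ with $y_1\to e$ in $AN$, and so $y'\to y_0$.

(a) We have $J_\la1=\Psi+O(1/t)$, where $\Psi=J_{2\rho}1$ has integral one. For two independent samples $y,\tilde y$ of $\tilde m_t$, the element $\tilde y^{-1}y$ tends to infinity in probability. By Theorem~\ref{thm:mixing}, the vector $\int e^{i\te\si(y,\eta_0)/t}R(y)\Psi^\circ\,d\tilde m_t$ therefore has norm at most $\ep_t$. By tightness, $\int e^{i\te\si(y,\eta_0)/t}d\tilde m_t\to\hat p(\te)$ uniformly. Finally, $\int J_{\la'}\phi=(1+O(1/t))\int\phi$. Now (a) follows from \eqref{eqn:factor}.

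(b) Let $v$ and $\phi$ be unit vectors of $L^2(\F)$ that are constant on the $\al$-fibers, with $\int\phi=0$. Then $\int J_{\la'}\phi=0$. The derivatives of $J_\la v$ and $J_{\la'}\phi$ along $P_\al$ do not fall on $v$ or $\phi$, so they are bounded in $L^2$. The same holds for $R(y')J_\la v$ when $y'$ stays in a compact subset of $AN$.

Let $S<P_\al$ be a subgroup locally isomorphic to $\SL(2,\R)$ attached to the root $\al$. Write $e^{tY}=aa'$ with $a\in S\cap A$ and $\al(\log a')=0$. Then $a'$ centralizes $S$, so $R(a')$ preserves $\|\cdot\|_S$. Moreover $|\ka(a)|\gtrsim t$. By Theorem~\ref{thm:mixing} and tightness, the right side of \eqref{eqn:factor} tends to zero uniformly in $v$, $\phi$ and $\te$.
\end{proof}

\subsection{Contraction along the fibers gives a spectral gap}

Let $\de=\de_0/4$. For $\phi\in C^\infty(\F)$, let $n_\phi(\eta)$ be the $\de$-H\"older norm (supremum plus H\"older constant) of the restriction of $\phi$ to the $\al$-fiber through $\eta$. Put
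\[
\|\phi\|_\al=\|n_\phi\|_2,\qquad
\|v\|_\al^*=\sup\Big\{\Big|\int v\phi\Big| \;\Big|\; \|\phi\|_\al\le1\Big\}.
\]
The norm $\|\cdot\|_\al$ asks for no regularity across the fibers. On functions that are constant on the fibers it is the $L^2$-norm.

\begin{proposition}\label{prop:gap}
For $|\te|\le1$, for every simple root $\al$ and for all $m\ge1$,
\[
\|T_\te\phi\|_\al\lesssim\|\phi\|_\al\qquad\text{and}\qquad
\|(QL_\te)^m1\|_\al^*\le\ep_t^{\,m}.
\]
\end{proposition}

\begin{proof}
We first use contraction on average, in the manner of Le Page \cite{LeP}. Let $\eta,\eta'$ lie in one $\al$-fiber and let $\mu(\ga)>0$. The vector $\si(\ga,\eta)-\si(\ga,\eta')$ is proportional to the coroot, so its length is comparable to the absolute value of its image under $2\rho$. By \eqref{eqn:contract},
\[
d(\ga\eta,\ga\eta')^\de+t^{-1}|\si(\ga,\eta)-\si(\ga,\eta')|
\le\ep_t\,\big(D(\ga,\eta)D(\ga,\eta')\,d(\eta,\eta')\big)^\de .
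\]
Sum over $\ga$, and use the Cauchy--Schwarz inequality and \eqref{eqn:mu}. This gives
\[
|T_\te\phi(\eta)-T_\te\phi(\eta')|\le\ep_t\,d(\eta,\eta')^\de\,\big(T_0(n_\phi^2)(\eta)\big)^{1/2}.
\]
Also $|T_\te\phi|^2\le T_0(n_\phi^2)$, and the function $T_0(n_\phi^2)$ is constant on the fibers. Integrating as in \eqref{eqn:T0}, we obtain the first assertion together with
\[
\|(1-E_\al)T_\te\phi\|_\al\le\ep_t\|\phi\|_\al .
\]
Hence $(T_\te Q)^2$ differs from $E_\al T_\te QE_\al T_\te Q$ by an operator of $\|\cdot\|_\al$-norm at most $\ep_t$. By Proposition~\ref{prop:onestep}(b), the operator $(T_\te Q)^2$ itself has norm at most $\ep_t$. Since $\int\phi\,(QL_\te)^m1=\int(T_\te Q)^m\phi$, the second assertion follows for $m\ge2$. For $m=1$ it follows from Proposition~\ref{prop:onestep}(a).
\end{proof}

\begin{corollary}\label{cor:partial}
For large $t$, the harmonic measure of $\mu_t$ on $G/P'$ has a density in $L^2$ for every non-minimal parabolic subgroup $P'$. This density tends to $1$ in $L^2$ as $t\to\infty$.
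\end{corollary}

\begin{proof}
It suffices to treat $P'=P_\al$. Since $L$ preserves integrals, $L^m1=1+\sum_{j=1}^m(QL)^j1$. By the proposition, $\|E_\al(QL)^j1\|_2\le\ep_t^{\,j}$. So $E_\al L^m1$ converges in $L^2$, and its limit is a stationary probability density on $G/P_\al$ within distance $\ep_t$ of $1$.
\end{proof}

For $j\ge1$ we set
\[
\la_j(\te)=\int_\F L_\te(QL_\te)^{j-1}1 .
\]
Note that $\la_j(-\te)=\overline{\la_j(\te)}$, that $\la_1(0)=1$, and that $\la_j(0)=0$ for $j\ge2$.

\begin{corollary}\label{cor:lambda}
Fix an integer $n$. On the ball $|\te|\le1$ we have $\|\la_1-\hat p\|_{C^n}\le\ep_t$, and $\|\la_j\|_{C^n}\le\ep_t^{\,j}$ for all $j\ge2$.
\end{corollary}

\begin{proof}
We have $\la_j=\int T_\te1\cdot(QL_\te)^{j-1}1$, so the case $n=0$ follows from Propositions~\ref{prop:onestep}(a) and \ref{prop:gap}. The Leibniz rule gives $\|\la_j\|_{C^{2n}}\lesssim j^{2n}C_0^{\,j}$. Now apply the interpolation inequality $\|\cdot\|_{C^n}^2\lesssim\|\cdot\|_{C^0}\|\cdot\|_{C^{2n}}$.
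\end{proof}

\section{Pairing opposite flags}\label{sec:pairing}

\subsection{The pairing}

The group $G$ acts on $Z=\F\times\fa$ by $g(\eta,H)=(g\eta,H+\si(g,\eta))$. Write $z_g=(g\eta_0,\si(g,\eta_0))$. We regard a function $u$ on $Z$ as a density with respect to $d\eta\,dH$, and again denote convolution by $\mu$ by $L$:
\[
Lu(\eta,H)=\sum_\ga\mu(\ga)\,e^{-2\rho\si(\ga,\eta)}\,u\big(\ga(\eta,H)\big).
\]
Define a rescaled Fourier transform and weighted norms by
\[
\hat u(\te)=\int_\fa u(\cdot,H)\,e^{i\te(H)/t}\,dH,\qquad
\|u\|_{(n)}^2=t^r\int_Z|u|^2\,(1+|H|/t)^{2n}\,d\eta\,dH .
\]
Then $\widehat{Lu}(\te)=L_\te\hat u(\te)$. By Plancherel's theorem, $\|u\|_{(n)}$ is comparable to the Sobolev norm of order $n$ of the $L^2(\F)$-valued function $\hat u$.

\begin{definition}
For functions $f$ on $\F$ and $u$ on $Z$, define a function on $\GG$ by
\[
B(f,u)(g)=\sum_{\ga\in\Ga}f(\ga g\xi_0)\,u(z_{\ga g})\,\De(\ga g).
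\]
\end{definition}

We shall also need a truncated version. Fix smooth functions $\zeta_1:\R\to[0,1]$ and $\zeta_2:\fa\to[0,1]$. We require $\zeta_1=0$ on $(-\infty,1]$ and $\zeta_1=1$ on $[2,\infty)$, while $\zeta_2=1$ for $|H|\le\frac12$ and $\zeta_2=0$ for $|H|\ge1$. Let $0<\tau<\frac12$ and
\begin{equation}\label{eqn:ell}
\ell\ge\max\{t,\ C_1\log(1/\tau)\}.
\end{equation}
Here $C_1$ is a constant, supplied by Lemma~\ref{lem:tails}, such that $\De(\bar n)\ge\tau$ implies $|\si(\bar n,\eta_0)|\le\ell/4$. Put $\zeta(g)=\zeta_1(\De(g)/\tau)\,\zeta_2(H(g)/\ell)$. Define $B^\zeta(f,u)$ by inserting the factor $\zeta(\ga g)$ in the series for $B(f,u)$.

\begin{lemma}\label{lem:bounded}
For $n\ge r$ we have
\begin{gather*}
\|B(f,u)\|_2\lesssim\|f\|_2\,\|u\|_{(r)},\\
\|B(f,u)-B^\zeta(f,u)\|_2\lesssim\big(\tau^{\de_0/2}+(\ell/t)^{r-n}\big)\,\|f\|_2\,\|u\|_{(n)} .
\end{gather*}
\end{lemma}

\begin{proof}
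Let $W(g)=t^{-r}(1+|\si(g,\eta_0)|/t)^{-2r}$. By \eqref{eqn:packing} and \eqref{eqn:haar}, we have $\sum_\ga(W\De)(\ga g)\lesssim1$. The Cauchy--Schwarz inequality and unfolding give
\[
\|B(f,u)\|_2^2\lesssim\int_G|f(g\xi_0)|^2\,|u(z_g)|^2\,W(g)^{-1}\De(g)\,dg\lesssim\|f\|_2^2\,\|u\|_{(r)}^2 .
\]
Where $\zeta\ne1$, either $\De<2\tau$ or $|\si(g,\eta_0)|\ge\ell/4$. On restricting to the first set, the bound for $\sum_\ga(W\De)(\ga g)$ improves to $\tau^{\de_0}$, by Lemma~\ref{lem:tails}. For the second set, use $\|u\one_{|H|\ge\ell/4}\|_{(r)}\lesssim(\ell/t)^{r-n}\|u\|_{(n)}$.
\end{proof}

\begin{lemma}\label{lem:transfer}
We have $B(Lf,u)=B(f,Lu)$ and $R(e^{H})B(f,u)=B(f,u(\cdot,\cdot+H))$.
\end{lemma}

\begin{proof}
By \eqref{eqn:haar}, the function $B(f,u)$ is a constant multiple of the density of the push-forward of $f\,d\xi\otimes u\,d\eta\,dH$ from $G/M$ to $\Ga\backslash G/M$. This push-forward does not change if both factors are moved by the same $\ga\in\Ga$. Thus $B(\ga_*f,u)=B(f,\ga^{-1}_*u)$, and we average over $\ga$ with respect to the symmetric measure $\mu$. The second identity holds because $g\xi_0$, $g\eta_0$ and $\De(g)$ are right $A$-invariant.
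\end{proof}

\subsection{Regularity along root subgroups}

We show that $B^\zeta(f,u)$ varies little over small pieces of $U_\al$-orbits, and that its averages over large pieces are controlled by $\|\cdot\|_\al^*$. The exponent $b$, which depends only on $G$, is enlarged finitely many times in this subsection and is fixed afterwards.

\begin{lemma}\label{lem:smooth}
Let $X$ be a unit vector in the Lie algebra of $\bar N$. Then
\[
\|XB^\zeta(f,u)\|_2\lesssim\tau^{-b}e^{b\ell}\ell^r\,\|f\|_2\,\|u\|_{C^1(Z)} .
\]
If $f=1$, the same bound holds for $\|B^\zeta(1,u)\|_G$.
\end{lemma}

\begin{proof}
The function $f(g\xi_0)$ is right $\bar N$-invariant, and it is constant if $f=1$. On the other factors, the right derivative along $X$ at $g$ is the left derivative along $\Ad(g)X$. On the support of $\zeta$ we have $\|\Ad\,g\|\lesssim\tau^{-b}e^{b\ell}$. The left derivatives of $u(z_g)\De(g)\zeta(g)$ are $\lesssim\|u\|_{C^1}\De(g)$. It remains to note that $\|B(|f|,\one_{|H|\le2\ell})\|_2\lesssim\ell^r\|f\|_2$, which is the first estimate of Lemma~\ref{lem:bounded} with $\ell$ in place of $t$.
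\end{proof}

Fix a simple root $\al$. For $s\in\R$, let $u\mapsto u^{(s)}$ be the automorphism of $U_\al$ that multiplies $\fg_{-\al}$ by $e^s$ and $\fg_{-2\al}$ by $e^{2s}$. Fix a smooth, compactly supported, symmetric probability density $\vartheta$ on $U_\al$ that is invariant under conjugation by $M$. The operators
\[
S_s=\int_{U_\al}R(u^{(s)})\,\vartheta(u)\,du
\]
are self-adjoint contractions commuting with $R(M)$, and
\begin{equation}\label{eqn:shift}
S_sR(e^H)=R(e^H)S_{s+\al(H)} .
\end{equation}
There is a constant $c_2\in(0,1]$ such that, for $s\ge0$,
\begin{equation}\label{eqn:S}
\|(1-S_{-s})\Psi\|_2\lesssim e^{-s}\max_X\|X\Psi\|_2,\qquad
\|S_s\Psi^\circ\|_2\lesssim e^{-c_2s}\|\Psi\|_G .
\end{equation}
Here $X$ ranges over the unit vectors in the Lie algebra of $U_\al$. The first inequality is the mean value estimate. For the second, expand the square and apply Theorem~\ref{thm:mixing}, noting that $|\ka(u^{(s)})|\gtrsim s$ when $|\log u|\ge e^{-s/2}$.

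\begin{lemma}\label{lem:average}
Suppose that $\hat v$ is continuous and supported in $|\te|\le1$, and that $|\al(H)|\le s$ whenever $|H|\le\ell$. Then
\[
\|S_sB^\zeta(f,v)\|_2\lesssim\tau^{-b}(\ell/t)^r\,\|f\|_2\,\sup_\te\|\hat v(\te)\|_\al^* .
\]
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\GG)$ be $M$-invariant with $\|\psi\|_2=1$. Unfold the series in the coordinates $g=k\bar ne^H$, and apply Fourier inversion to $v$. This gives
\begin{equation}\label{eqn:unfold}
\Big|\int B^\zeta(f,v)\,S_s\psi\Big|\lesssim t^{-r}\,\sup_\te\|\hat v(\te)\|^*_\al
\int_K\int_{|H|\le\ell}|f(k\xi_0)|\,\sup_{|\te|\le1}\|\phi_{k,H,\te}\|_\al\,dH\,dk .
\end{equation}
Here $\phi_{k,H,\te}$ is the smooth function on $\F$, compactly supported in $k\bar N\eta_0$, defined by
\[
\phi_{k,H,\te}(k\bar n\eta_0)=\zeta_1(\De(\bar n)/\tau)\,e^{-i\te\si(\bar n,\eta_0)/t}\,(S_s\psi)(k\bar ne^H).
\]

We estimate its norm. In the chart $\bar n\mapsto k\bar n\eta_0$, the $\al$-fibers are the cosets $\bar nU_\al$. Let $\Omega=\{\bar n\mid\De(\bar n)\ge\tau/2\}$. By Lemma~\ref{lem:tails}, the first derivatives on $\Omega$ of the chart, of its inverse, and of the first two factors of $\phi_{k,H,\te}$ are $\lesssim\tau^{-b}$. If $\bar n$ and $\bar nu$ both lie in $\Omega$, with $u\in U_\al$, then $|\log u|\lesssim\tau^{-b}$. Furthermore,
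\[
k\bar nue^H=k\bar ne^H\,u^{(\al(H))}\qquad\text{and}\qquad\al(H)\le s .
\]

Let $\psi^*(g)$ be the average of $|\psi(gu^{(s)})|$ over the ball $|\log u|\le\tau^{-b}$ in $U_\al$, with $b$ sufficiently large. Then $\|\psi^*\|_2\le1$. Derivatives of $S_s\psi$ along $U_\al$ can be placed on $\vartheta$. After enlarging $b$, the preceding remarks therefore give
\[
n_{\phi_{k,H,\te}}(k\bar n\eta_0)\lesssim\tau^{-b}\,\psi^*(k\bar ne^H)\qquad(\bar n\in\Omega).
\]
The function $\De$ is Lipschitz on $\F$. Hence an $\al$-fiber that meets the support of $\phi_{k,H,\te}$ meets $k\Omega\eta_0$ in a set of fiber measure $\gtrsim\tau^{\dim\F}$. Enlarging $b$ once more, we obtain
\[
\|\phi_{k,H,\te}\|_\al^2\lesssim\tau^{-2b}\int_{\bar N}\psi^*(k\bar ne^H)^2\,\De(\bar n)\,d\bar n .
\]
By \eqref{eqn:packing} and \eqref{eqn:haar}, the integral of the right side over $k\in K$ and $|H|\le\ell$ is
\[
\lesssim\tau^{-2b}\int_{\GG}\psi^*(g)^2\sum_{\ga:\,|H(\ga g)|\le\ell}\De(\ga g)\,dg\lesssim\tau^{-2b}\ell^r .
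\]
The Cauchy--Schwarz inequality in \eqref{eqn:unfold} completes the proof.
\end{proof}

\section{The absolute continuity theorem}

\subsection{Statement of the theorem and sketch of proof}

In this section we assume $r\ge4$.

\begin{theorem}\label{thm:main}
For all sufficiently large $t$, the harmonic measure of $\mu_t$ on $\F$ is equivalent to $d\eta$, and its density belongs to $L^2(\F)$.
\end{theorem}

We deduce the theorem from an a priori estimate. It says that the $L^2$-norm of an almost stationary density is controlled by its mass.

\begin{proposition}\label{prop:apriori}
There is $\be_0>0$ such that the following holds for all sufficiently large $t$ and all $z\in(0,1)$. Suppose that $f_i\ge0$ and $\|f_i\|_2=1$, and that
\[
f_i=zLf_i+a_i+e_i ,
\]
where the $a_i\ge0$ are constants and $\|e_i\|_2\to0$. Then $\liminf\int f_i\ge\be_0$.
\end{proposition}

The proof goes as follows.
\begin{enumerate}[leftmargin=45pt,nosep]
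\item[(\S\ref{sec:transience})] We define a Fourier multiplier $1-\La_z$ and show that its reciprocal is square-integrable.
\item[(\S\ref{sec:lift})] We lift $f_i$ to a function $F$ on $\GG$ that controls it.
\item[(\S\ref{sec:remainder})] We show that the multiplier sends $F$ to a small function $I$.
\item[(\S\ref{sec:correlations})] We show that the correlations of $I$ along $A$ are integrable.
\item[(\S\ref{sec:conclusion})] We divide by the multiplier and conclude.
\end{enumerate}

\subsection{Meandering is transient}\label{sec:transience}

Put $\La_z=\sum_{j\ge1}z^j\la_j$.

\begin{lemma}\label{lem:transience}
There is $\te_0\in(0,1)$, depending only on $p$, such that the following holds for large $t$ and all $z\in(0,1)$. The function $1-\La_z$ has no zero in the ball $|\te|\le\te_0$, and
\[
\int_{|\te|\le\te_0}\frac{d\te}{|1-\La_z(\te)|^2}\lesssim1 .
\]
\end{lemma}

\begin{proof}
Let $\La=\La_z/z$. By Corollary~\ref{cor:lambda}, we have $\|\La-\hat p\|_{C^2}\le\ep_t$. Also $\La(0)=1$, and $\mathrm{Re}\,\La$ is even. The Hessian of $\mathrm{Re}\,\hat p$ at $0$ is negative definite, and the mean of $p$ is non-zero. Hence there are $\te_0>0$ and linear coordinates $\te=(\te_1,\te')\in\R\times\R^{r-1}$ such that
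\[
1-\mathrm{Re}\,\La(\te)\gtrsim|\te|^2\quad\text{and}\quad
\partial_{\te_1}\mathrm{Im}\,\La(\te)\gtrsim1\qquad(|\te|\le\te_0).
\]
Since $1-\La_z=(1-z)+z(1-\La)$, we get
\[
|1-\La_z|\ge\max\{1-z,\ z|1-\La|\}\gtrsim|1-\La| .
\]
Use $y=\mathrm{Im}\,\La$ as a variable in place of $\te_1$. The integral is then
\[
\lesssim\int_{|\te'|\le1}\int_\R\frac{dy\,d\te'}{|\te'|^4+y^2}=\pi\int_{|\te'|\le1}\frac{d\te'}{|\te'|^2},
\]
which is finite because $r-1\ge3$.
\end{proof}

\subsection{The lift \texorpdfstring{$F$}{F} controls \texorpdfstring{$f$}{f}}\label{sec:lift}

Until Section~\ref{sec:conclusion} we drop the index $i$. Thus $f\ge0$, $\|f\|_2=1$ and $f=zLf+a+e$. We may assume $\|e\|_2\le1$. Put
\[
\be=\int f+\|e\|_2\le2 .
\]
Integrating the equation shows that $a\le\be$.

Fix an everywhere positive Schwartz function $\omega$ on $\fa$ whose Fourier transform $\hat\omega$ is supported in $|\te|\le\te_0$. For instance, convolve a Gaussian with $|\omega_1|^2$, where $\hat\omega_1$ is a bump function with small support. Set
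\[
v_0(\eta,H)=t^{-r}\omega(H/t),\qquad F=B(f,v_0).
\]

\begin{lemma}\label{lem:control}
We have $1\lesssim\|F^\circ\|_2+\be$.
\end{lemma}

\begin{proof}
Let $u$ be the indicator function of $\{|H|\le1\}$ in $Z$. The terms of the series $B(f,u)$ are non-negative, so
\[
\|B(f,u)\|_2^2\ge\int_Gf(g\xi_0)^2\,u(z_g)\,\De(g)^2\,dg\gtrsim1 .
\]
By Lemma~\ref{lem:transfer}, $B(f,u)=zB(f,Lu)+B(a+e,u)$. The last term has norm $\lesssim\be$, by the first estimate of Lemma~\ref{lem:bounded} with $1$ in place of $t$.

We claim that $Lu\lesssim v_0$. Since $Lu$ vanishes unless $|H|\lesssim t$, it suffices to show that $Lu\lesssim t^{-r}$. Let $\eta=k\eta_0$ and $g=ke^H$. Then
\begin{align*}
2\rho\si(\ga,\eta)&=2\rho\si(\ga g,\eta_0)-2\rho(H),\\
2\rho\ka(\ga)\ge2\rho\si(\ga,k\xi_0)&=2\rho\si(\ga g,\xi_0)+2\rho(H).
\end{align*}
By \eqref{eqn:mu} and \eqref{eqn:packing}, it follows that $Lu(\eta,H)\lesssim t^{-r}\sum_\ga u(z_{\ga g})\De(\ga g)\lesssim t^{-r}$.

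The claim gives $0\le B(f,Lu)\lesssim F$. Finally, $\int F\lesssim\be$ by \eqref{eqn:haar}.
\end{proof}

\subsection{The remainder \texorpdfstring{$I$}{I} is small}\label{sec:remainder}

Define functions $v_j$, $u_j$ and $w$ on $Z$ by
\[
\hat v_j=\hat\omega\cdot(QL_\te)^j1,\qquad \hat u_j=\hat\omega\,\la_j,\qquad
\hat w=\hat\omega\,(1-\La_z).
\]
Thus $Lv_{j-1}=u_j+v_j$ and $w=v_0-\sum_{j\ge1}z^ju_j$. Fix $n$. By the Leibniz rule and Corollary~\ref{cor:lambda}, for large $t$ we have
\begin{equation}\label{eqn:norms}
\|v_j\|_{(n)}\lesssim(1+j)^nC_0^{\,j},\qquad \|w\|_{(n)}\lesssim1,\qquad
\|u_j\|_{(r)}\le\ep_t^{\,j}\quad(j\ge2).
\end{equation}
The norm of $QL_\te$ on $C^1(\F)$ is at most $e^{C_2t}$ for a constant $C_2$. Fourier inversion therefore gives
\begin{equation}\label{eqn:C1}
\|v_j\|_{C^1}\lesssim t^{-r}e^{C_2jt},\qquad\|w\|_{C^1}\lesssim t^{-r}.
\end{equation}

Set $I=B(f,w)$. By Lemma~\ref{lem:transfer},
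\[
B(f,v_{j-1})=zB(f,u_j)+zB(f,v_j)+B(a+e,v_{j-1}).
\]
Iterating, we obtain for \emph{every} $m\ge1$ the identity
\begin{equation}\label{eqn:I}
I=z^mB(f,v_m)-\sum_{j>m}z^jB(f,u_j)+\sum_{j=0}^{m-1}z^jB(a+e,v_j).
\end{equation}

By Proposition~\ref{prop:onestep}(a), we have $\|v_1\|_{(0)}\le\ep_t$. Hence $\|v_1\|_{(r)}^2\le\|v_1\|_{(0)}\|v_1\|_{(2r)}\le\ep_t$. The case $m=1$ of \eqref{eqn:I} now yields
\begin{equation}\label{eqn:small}
\|I\|_2\lesssim\ep_t+\be .
\end{equation}

\subsection{The correlations of \texorpdfstring{$I$}{I} are integrable}\label{sec:correlations}

We use \eqref{eqn:I} again, with $m$ adapted to the scale.

\begin{lemma}\label{lem:corr}
For large $t$ and all $H\in\fa$,
\[
|\langle R(e^H)I^\circ,I^\circ\rangle|\lesssim\|I\|_2\,(1+|H|/t)^{-r-1}+C_H\|e\|_2 ,
\]
where $C_H$ does not depend on $f$, $a$ or $e$.
\end{lemma}

\begin{proof}
Choose a simple root $\al$ with $|\al(H)|\gtrsim|H|$. After replacing $H$ by $-H$ if necessary, we may write $\al(H)=-2s$ with $s\ge0$. Put $x=s/t$. We may assume that $x$ exceeds any given constant, since the assertion is otherwise trivial. By \eqref{eqn:shift},
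\[
\langle R(e^H)I^\circ,I^\circ\rangle=\langle R(e^H)(1-S_{-s})I,\,I^\circ\rangle+\langle R(e^H)I^\circ,\,S_sI^\circ\rangle .
\]
So it suffices to prove that
\begin{equation}\label{eqn:two}
\|(1-S_{-s})I\|_2\lesssim x^{-r-1}\qquad\text{and}\qquad
\|S_sI^\circ\|_2\lesssim x^{-r-1}+C_H\|e\|_2 .
\end{equation}

Let $b_0=1+\log C_0$. We choose the parameters as follows:
\[
\boxed{\ m=\lceil\log x\rceil,\qquad n=\lceil b_0\rceil+2r+2,\qquad
\tau=x^{-2(b_0+r+2)/\de_0},\qquad \ell=c_3s\ }
\]
Here $c_3>0$ is a constant so small that $b\ell\le c_2s/2$ and that the hypothesis on $\ell$ in Lemma~\ref{lem:average} holds. Condition \eqref{eqn:ell} holds for large $x$. Neither $n$ nor the exponent in $\tau$ depends on $t$.

By \eqref{eqn:norms}, the functions $w,v_0,\dots,v_m$ have $\|\cdot\|_{(n)}\lesssim x^{b_0}$. Suppose that one of them is the second argument of $B$, and that the first argument is $f$ or $1$. By Lemma~\ref{lem:bounded}, replacing $B$ by $B^\zeta$ then causes an error of norm $\lesssim x^{-r-2}$.

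For the first inequality in \eqref{eqn:two}, we combine \eqref{eqn:S}, Lemma~\ref{lem:smooth} and \eqref{eqn:C1}:
\[
\|(1-S_{-s})B^\zeta(f,w)\|_2\lesssim e^{-s}\tau^{-b}e^{b\ell}x^r\le e^{-x/2}\tau^{-b}x^r\lesssim x^{-r-1}.
\]

For the second, we treat the terms of \eqref{eqn:I} one at a time. Subtracting the mean commutes with $S_s$ and does not increase norms. By Lemma~\ref{lem:average} and Proposition~\ref{prop:gap},
\[
\|S_sB^\zeta(f,v_m)\|_2\lesssim\tau^{-b}x^r\ep_t^{\,m}.
\]
The factor $\tau^{-b}x^r$ is a fixed power of $x$, while $\ep_t^{\,m}\le x^{-\log(1/\ep_t)}$. So this term is $\lesssim x^{-r-1}$ once $t$ is large. The sum over $j>m$ has norm $\lesssim\ep_t^{\,m}$ by \eqref{eqn:norms}, and is handled in the same way. For $j<m$, we use \eqref{eqn:S}, Lemma~\ref{lem:smooth} and \eqref{eqn:C1} to get
\[
\|S_sB^\zeta(1,v_j)^\circ\|_2\lesssim e^{-c_2s}\,\tau^{-b}e^{b\ell}x^r\,e^{C_2mt}\lesssim x^{-r-2},
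\]
because $C_2m\le c_2x/4$ for large $x$. There are $m\le x$ such terms, and $a\le2$. Finally, $\sum_{j<m}\|B(e,v_j)\|_2\lesssim x^{b_0+1}\|e\|_2$. This proves \eqref{eqn:two}.
\end{proof}

\subsection{The harmonic measure has a density}\label{sec:conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
We restore the index $i$. Pass to a subsequence along which $\int f_i$ tends to $\be_*=\liminf\int f_i$. Let $\varrho_i$ be the spectral measure of $F_i^\circ$, defined by
\[
\langle R(e^H)F_i^\circ,F_i^\circ\rangle=\int_{\fa^*}e^{-i\te(H)/t}\,d\varrho_i(\te).
\]
By the second identity of Lemma~\ref{lem:transfer}, multiplying $\hat u$ by a test function of $\te$ applies the same spectral multiplier to $B(f,u)$. Hence $\varrho_i$ is supported in $|\te|\le\te_0$, and the spectral measure of $I_i^\circ$ is $|1-\La_z|^2\varrho_i$.

The masses $\|F_i^\circ\|_2^2$ are bounded, so we may assume that $\varrho_i$ converges weakly to a measure $\varrho$. By \eqref{eqn:small} and Lemma~\ref{lem:corr},
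\[
\Big|\int e^{-i\te(Y)}\,|1-\La_z|^2\,d\varrho\Big|\lesssim(\ep_t+\be_*)(1+|Y|)^{-r-1}\qquad(Y\in\fa).
\]
The right side is integrable. By Fourier inversion, the measure $|1-\La_z|^2\varrho$ has a density $\lesssim\ep_t+\be_*$. Lemma~\ref{lem:transience} then gives
\[
\lim_i\|F_i^\circ\|_2^2=\varrho(\fa^*)\lesssim\ep_t+\be_* .
\]
Together with Lemma~\ref{lem:control}, this yields $1\lesssim(\ep_t+\be_*)^{1/2}+\be_*$. Neither the implied constant nor $\ep_t$ depends on $z$. For large $t$, the number $\be_*$ is therefore at least a fixed $\be_0>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that the spectral radius of $L$ on $L^2(\F)$ is at most one. Suppose that it equals $1/z>1$. The spectral radius of a positive operator on $L^2$ belongs to its spectrum, so $\|(1-z'L)^{-1}\|\to\infty$ as $z'\uparrow z$. These resolvents are positive operators. Hence there are $z_i\uparrow z$ and $h_i\ge0$ with $\|h_i\|_2\to0$ such that $f_i=(1-z_iL)^{-1}h_i\ge0$ has norm one. Then $e_i=f_i-zLf_i\to0$, and so $(1-z)\int f_i=\int e_i\to0$. This contradicts Proposition~\ref{prop:apriori}.

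Consequently, for each $z\in(0,1)$, the probability density
\[
f_z=(1-z)\sum_{j\ge0}z^jL^j1
\]
belongs to $L^2(\F)$. It satisfies $f_z=zLf_z+(1-z)$. Apply Proposition~\ref{prop:apriori} to the constant sequence $f_z/\|f_z\|_2$. This gives $\|f_z\|_2\le1/\be_0$. Any weak limit $f$ of $f_z$ as $z\to1$ is a probability density in $L^2(\F)$ with $Lf=f$.

The lattice $\Ga$ is Zariski dense, so the stationary measure is unique and equals $f\,d\eta$. Since the support of $\mu$ is symmetric and generates $\Ga$, the equation $Lf=f$ shows that $\{f>0\}$ is $\Ga$-invariant up to a null set. The action of $\Ga$ on $\F$ is ergodic, so $f>0$ almost everywhere.
\end{proof}

\section{Examples and historical remarks}

\subsection{Examples}

\begin{example}[Modular groups]
For $n\ge5$, Theorem~\ref{thm:A} applies to $\SL(n,\Z)$, to its subgroups of finite index, and to every uniform lattice in $\SL(n,\R)$. Each of them gives a counterexample to the conjecture stated in the introduction. By Theorem~\ref{thm:B}, the group $\SL(3,\Z)$ already carries a finitely supported generating measure whose harmonic measure on the projective plane is absolutely continuous.
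\end{example}

\begin{example}[Irreducibility is needed]
Let $\mathcal O$ be the ring of integers of a totally real field of degree $r\ge4$. Theorem~\ref{thm:A} applies to the action of $\SL(2,\mathcal O)$ on the product of $r$ circles. Its conclusion fails for the reducible lattice $\SL(2,\Z)^r$ in the same Lie group. Indeed, by \cite{GL}, the projection of the harmonic measure to each circle is singular. Our proof uses irreducibility through Theorem~\ref{thm:mixing}.
\end{example}

\subsection{Historical remarks}\label{sec:history}

Furstenberg's discretization of Brownian motion \cite{Fur} was extended by Lyons and Sullivan \cite{LS}. Both constructions give measures of infinite support. For finite support, singularity was proved by Guivarc'h and Le Jan \cite{GL} for the modular group, and by Randecker and Tiozzo \cite{RT} for cusped hyperbolic manifolds. Kosenko and Tiozzo \cite{KT} proved it for a class of walks on cocompact Fuchsian groups. In higher rank, Lee, van Limbeek and Tiozzo \cite{LLT} proved singularity results for discrete subgroups of infinite covolume.

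The earlier absolutely continuous examples with finite support, among them those of \cite{BPS,Bou,BQ18,Kit}, generate non-discrete groups. The idea of deriving regularity of a stationary measure from a spectral gap at high frequencies is Bourgain's \cite{Bou}. It was developed further by Benoist and Quint \cite{BQ18}, and Corollary~\ref{cor:partial} follows the same principle.

The proof of Theorem~\ref{thm:main} does not produce such a gap on the full flag manifold. Its closest relatives lie elsewhere. The condition $r-1\ge3$ is the dimension condition for weak disorder in \cite{IS,Bol}. The same rank threshold appears, for directional flows of Anosov subgroups, in the work of Burger, Landesberg, Lee and Oh \cite{BLLO}. The corrected multiplier $1-\La_z$, and its use together with an a priori bound, are modeled on the lace expansion \cite{Sla}.

\end{document}
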